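# Join-the-Shortest Queue on Grids: Polylogarithmic State Space Collapse, with and without Abandonment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study load balancing on the $d$-dimensional torus of side $n$, where each job is offered two adjacent servers and joins the shorter queue. We prove that for every $d\ge2$ the underlying allocation process, known as greedy graphical allocation, keeps the difference between the largest and the smallest load below $(\log n)^C$ with high probability, at any time. The previous bound was $O(n\log n)$. This confirms on tori, up to the power of the logarithm, the prediction of Peres that the loads fluctuate like a Gaussian free field.

We then consider a large slotted system with unit service times, load $\lambda$ and abandonment probability $\gamma$. For $\lambda\le1$, its steady state mean queue length is polylogarithmic in $1/(1-\lambda+\gamma)$. In overload, it exceeds the fluid value $(\lambda-1)/\gamma$ by at most a polylogarithm of $1/\gamma$.

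The proof rests on an exact representation: given the history of the loads, the effect of one extra job spreads by a doubly stochastic averaging process. We combine this with a multiscale isoperimetric inequality and a De Giorgi iteration.

## 1. Introduction

Join-the-Shortest Queue (JSQ) performs well in heavy traffic because it keeps all queues nearly equal, so that the servers act as a single pooled resource. This is called State Space Collapse (SSC). Jhunjhunwala, Zubeldia and Maguluri [12] proved SSC for JSQ with abandonment (JSQ-A), and used it to find the limiting queue length distribution in underload, at critical load and in overload. In their model the number of servers is fixed, and every job can use every server.

In a large system, a job can often use only a few nearby servers. The central question is then whether local comparisons still pool the whole system. On expanders they do [19]. On a grid, a large region has a comparatively small boundary, and drift arguments bound the imbalance only by a quantity of the order of the diameter.

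Peres suggested, as reported by Bansal and Feldheim [3], that the true imbalance should match that of the Gaussian free field up to a logarithmic factor. On grids of dimension at least two, it would then be polylogarithmic. We prove that it is, and derive the consequences for queues with and without abandonment.

### 1.1 Main Contributions

Fix $d\ge2$, and place one server at each site of the torus of side $n$.

1. **State Space Collapse.** When jobs only arrive, the largest and smallest loads differ by at most $(\log n)^C$ with overwhelming probability, uniformly in time (Theorem 2). The dimension cannot be lowered, since on the cycle the difference is at least of order $\sqrt n$ [16].

2. **Classic and critical heavy traffic.** Let $\lambda\le1$ and $\delta=1-\lambda+\gamma$. With at least $1/\delta$ servers, the steady state mean queue length lies between $c\log(1/\delta)$ and $(\log(1/\delta))^C$ (Theorem 1). For comparison, an isolated queue has length of order $1/(1-\lambda)$ when $\gamma=0$, and of order $\gamma^{-1/2}$ when $\lambda=1$.

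3. **Overload.** For $\lambda>1$, servers idle at most a fraction $\gamma(\log(1/\gamma))^C$ of the time (Theorem 1).

We do not identify the optimal power of the logarithm. The queueing results assume unit service times.

### 1.2 Summary of Our Techniques

1. **An averaging representation.** We regard an extra job as a pending arrival. Two arrivals that would join the same server are interchangeable. As a result, the conditional law of the pending arrival evolves by repeated averaging (Lemma 2). This plays the role of the Helffer–Sjöstrand representation for reversible interfaces [11, 15], although our process is not reversible and its stationary law is unknown.

2. **Smoothing.** The averaging is degenerate, because mass need not cross an edge whose two loads are far apart. We compare the system with copies restarted from a flat state at many time scales, and show that such edges are too sparse to form barriers. An entropy estimate, in the spirit of [4], then shows that the response to a perturbation is smooth (Lemma 6). Multiscale proofs of isoperimetry are familiar from correlated percolation [20]. Dimension two is borderline and needs an additional argument.

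3. **From typical sites to all sites.** Suppose that all loads are within $A$ of their mean. We show that most loads are much closer than that. We then remove the exceptional set by a level set iteration modelled on that of De Giorgi [7]. This replaces $A$ by $A/2$, until $A$ is polylogarithmic.

### 1.3 Related Work

Steady state SSC for JSQ with a fixed number of servers is proved in [8], and with abandonment in [12]. Mean field limits on graphs require growing degrees [5]. Bounded degree graphs have been studied through approximations [10].

Two-choice allocation goes back to Azar, Broder, Karlin and Upfal [2], and its graphical version to Kenthapadi and Panigrahy [13]. Peres, Talwar and Wieder [19] bounded the gap by $\log n$ divided by the edge expansion, which gives $O(n\log n)$ on tori. Their exponential potential underlies our Lemma 5. Olesker-Taylor, Sauerwald and Zanetti [18] treat removals, and show for a synchronous version that the average load difference across an edge is bounded. Okechukwu [16] obtains lower bounds from the diffusive spread of influence.

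Logarithmic and polylogarithmic bounds on tori were known for other mechanisms. The strategies of [3, 17] use the loads of distant servers. In dynamic averaging [1, 14], neighbours repeatedly equalize their existing loads, so the dynamics is linear. The rule studied here uses one local comparison and never moves a job.

### 1.4 Basic Notations

Let $\mathbb T=(\mathbb Z/n\mathbb Z)^d$, with graph distance $|x-y|$. For a function $\phi$ on $\mathbb T$, we write $\bar\phi$ for its mean, and $[\phi]_r(x)$ for its average over the cube $x+\{0,\dots,r-1\}^d$. For an edge $e=\{x,y\}$, put $|\nabla_e\phi|=|\phi(x)-\phi(y)|$. For a function $F$ of the load vector, $D_xF$ is its change when one job is added at $x$.

A box has *size* $r$ if its sides lie in $[r/2,r]$. On such a box $Q$ we use the Poincaré inequality
$$\sum_{x\in Q}|\phi(x)-\operatorname{med}_Q\phi|\le Cr\sum_{e\subset Q}|\nabla_e\phi|. \tag{1}$$

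The constants $C,c>0$ depend only on $d$, and $n$ is large. The symbol $\Lambda$ denotes a factor of at most $(\log n)^C$, which may change from line to line. A quantity is *negligible* if it is at most $\exp(-c(\log n)^4)$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

We take unions over polynomially many sites and integer times without comment. The variables that we integrate have polynomially bounded second moments, so negligible events and negligible sets of times do not affect our estimates. Bounds on loads extend from integer times to all times, because w.o.p. a load changes by at most $(\log n)^4$ in a unit interval.

## 2. System model

A *token* is an ordered pair $(x,y)$ of adjacent sites. Given loads $h:\mathbb T\to\mathbb Z$, the token *points to* $x$ if $h(x)\le h(y)$, and to $y$ otherwise.

In the *allocation process* $h_t$, each token has an independent Poisson clock of rate $1/(2d)$. When the clock rings, one job is added at the site to which the token points. Thus each job chooses a uniform edge and joins its less loaded endpoint, with ties broken uniformly. Site $x$ receives jobs at rate
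$$1+\frac1{2d}\sum_{y\sim x}\operatorname{sgn}\big(h(y)-h(x)\big). \tag{2}$$

We write $H_t=h_t-\bar h_t$, and $\mathcal F_t$ for the history of the clocks, which is trivial for $t\le0$. The *flat start* is $h_0=0$. For the flat start, symmetry gives $\mathbb Eh_t(x)=t$.

The JSQ-A system runs in discrete time, with parameters $\lambda>0$ and $\gamma\in[0,1)$. Each slot consists of three steps.

1. Each job abandons independently with probability $\gamma$.
2. Jobs arrive according to the allocation process, run for time $\lambda$.
3. Each nonempty queue completes one job.

We write $q$ for the steady state queue length vector at the start of a slot.

### 2.1 Regimes of interest

Put $\delta=\gamma+(1-\lambda)^+$. The system is stable when $\delta>0$, and we consider small $\delta$. There are three regimes.

1. *Classic heavy traffic*, where $1-\lambda\ge\gamma$.
2. *Critical heavy traffic*, where $0\le1-\lambda<\gamma$.
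3. *Overload*, where $\lambda>1$.

## 3. Main results

### 3.1 Steady state queue lengths of JSQ-A

**Theorem 1.** *For every $d\ge2$ there are $c,C,\delta_0>0$ such that the following hold whenever $0<\delta\le\delta_0$ and $n^d\ge1/\delta$.*

*(a) In classic and critical heavy traffic,*
$$c\log(1/\delta)\le\mathbb Eq(x)\le(\log(1/\delta))^C.$$

*(b) In overload,*
$$0\le\mathbb Eq(x)-\frac{\lambda-1}{\gamma}\le(\log(1/\gamma))^C.$$

Some condition on $n$ is necessary. When $\gamma=0$, even a fully pooled system has order $1/(n^d\delta)$ jobs per server if $n^d\delta$ is small.

### 3.2 State Space Collapse

**Theorem 2.** *For every $d\ge2$ there are $c,C>0$ such that, for all large $n$ and all $t\ge0$, the allocation process with flat start satisfies*
$$\mathbb P\Big(\max_xh_t(x)-\min_xh_t(x)>(\log n)^C\Big)\le\exp\big(-c(\log n)^4\big).$$

Every allocation strategy has a gap of order at least $\log n$ with constant probability [3]. So the greedy rule is optimal on these graphs up to a polylogarithmic factor.

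## 4. Proof of Theorem 1

We couple systems by using the same clocks, and the same abandonment variable for the $i$-th job at each site. Each step of a slot preserves the order of two copies (see Lemma 1). Queue lengths increase with $\lambda$ and decrease with $\gamma$.

For ordered copies with the same parameters, the expected total difference contracts by a factor of at most $1-\gamma$ per slot. For arbitrary copies $q_t,q'_t$, comparison with the copy started from $q_0\vee q_0'$ shows that $\mathbb E\sum_x(q_t(x)-q_t'(x))^+$ is nonincreasing.

We suppress the site from the notation. If $\iota$ is the steady state probability that a server idles, then flow balance gives
$$\iota=1-\lambda+\gamma\,\mathbb Eq. \tag{3}$$

During $\delta^{-2}$ slots with $\lambda\le1$, a site is influenced only by sites within distance $C\delta^{-2}$, except with probability $e^{-c\delta^{-2}}$. This follows by counting paths of successive rings. For systems started from a constant state, we may therefore compute on the torus of side $m=\min(n,\lceil\delta^{-3}\rceil)$.

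Here $\log m\asymp\log(1/\delta)$ and $m^d\ge1/\delta$. By Theorem 2 and Poisson concentration for $\bar h_s$, there is an integer $B\le(\log(1/\delta))^C$ such that, w.o.p. in $m$,
$$|h_s(x)-s|\le B\qquad\text{for all }x\text{ and all }s\le5B/\delta. \tag{4}$$

**Classic heavy traffic.** Put $\varepsilon=1-\lambda\ge\delta/2$. For the upper bound we may switch off abandonments.

An arrival increases $\sum_xe^{\varepsilon q(x)/2}$ by no more than it would on average under uniform routing. Over one slot, the expectation of this sum is therefore multiplied by at most $e^{-\varepsilon^2/4}$, up to an additive $n^d$. This gives stability and $\mathbb Eq^2\le C\varepsilon^{-4}$.

Let $q_t$ be stationary, let $q'_t$ start from the constant $k=4B+2$, and take $t=\lceil2B/\varepsilon\rceil$. By (4), w.o.p. the second system never idles and $q'_t\le k-B$. Also,
$$\mathbb E(q-k)^+\ge\mathbb E(q_t-q_t')^+\ge\mathbb E(q_t-k)^++\mathbb E\big[(k-q'_t)\mathbf 1_{\{q_t>k\}}\big].$$
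Hence $\mathbb P(q>k)\le\mathbb E(q'_t-k+1)^+$, which is negligible. The second moment bound now gives $\mathbb Eq\le k+1$.

**Critical heavy traffic.** Here $\gamma\ge\delta/2$. Let $q_t'$ start empty, and take $t=\lceil1/\gamma\rceil$. This system is dominated by one with $\lambda=1$, $\gamma=0$ and initial state $B+1$. So (4) gives $\mathbb Eq'_t\le2B+2$. Since $\mathbb E(q_t-q'_t)\le e^{-1}\mathbb Eq$, we obtain $\mathbb Eq\le CB$.

**Lower bound.** With probability at least $1/2$, a queue has length at most $2\mathbb Eq$. If no token on its edges rings during the next $\lfloor2\mathbb Eq\rfloor+1$ slots, its server idles in the last of them. Thus $\iota\ge ce^{-4\mathbb Eq}$. For $\lambda\le1$, (3) and the upper bounds give $\iota\le CB\delta$. This completes the proof of (a).

**Overload.** The idle probability is nonincreasing in $\lambda$. By (3) and part (a) at $\lambda=1$, it is at most $CB\gamma$. Substituting in (3) proves (b). ∎

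## 5. Proof of Theorem 2

We first describe the response to extra jobs, and then state the a priori bounds and the smoothing estimate. The iteration is carried out in Section 5.3. The proofs of Lemmas 1, 3, 4 and 5 are in Appendix A, and the proof of Lemma 6 is in Appendix B.

### 5.1 The response to an extra job

**Lemma 1 (Coupling).** *Let $h,h'$ be allocation processes with the same clocks.*

*(a) If $h_0\le h_0'$, then $h_t\le h_t'$ for all $t$.*

*(b) For all integers $k\ge0$ and $m$,*
$$\mathbb E\int_0^\infty\#\{e:|\nabla_eh_t|\le k,\ |\nabla_eh'_t|\ge k+2\}\,dt\le C^{k+1}\,\mathbb E\sum_x(h_0'(x)-h_0(x)-m)^2 .$$

A site *fires* when it receives a job. The *block* of a firing is the set of tokens that point to the site just before it fires.

Given the trajectory of $h$ and a function $p_0$ on tokens, define the *averaging process* $p_t$ as follows. At each firing, the values on the block are replaced by their mean, and all other values are unchanged. The map $p_0\mapsto p_t$ is doubly stochastic. Write $P_t(x)$ for the sum of $p_t$ over the tokens that point to $x$ at time $t$.

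**Lemma 2 (Averaging representation).** *Let $h'_0=h_0+\mathbf 1_y$, and run both processes with the same clocks. Then $h'_t=h_t+\mathbf 1_{X_t}$ for a random site $X_t$. If a token $a$ initially points to $y$ and $p_0=\mathbf 1_a$, then*
$$\mathbb P\big(X_t=x\mid(h_s)_{s\le t}\big)=P_t(x).$$
*The same holds for a process that uses only a subset of the tokens.*

*Proof.* A token keeps pointing to its site when any other site is raised. Suppose that $h'=h+\mathbf 1_z$ and that token $b$ rings.

If $b$ does not point to $z$ in $h$, both systems route the job to the same site. Every token that pointed to $z$ still does.

If $b$ points to $z$ in $h$, then the new state of the first system equals the old state of the second. The second system sends its job to the site to which $b$ points in that state.

Thus $X_t$ is always the site to which a distinguished token points in $h_t$. Initially this token is $a$. Whenever its site fires, it is replaced by the token that rang. Given the trajectory of $h$, the ringing tokens are independent and uniform on their blocks. So the conditional law of the distinguished token is $p_t$. ∎

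**Lemma 3 (Concentration and locality).** *The following hold for any initial state and any $t\le n^C$.*

*(a) If $|D_xF|\le\phi(x)$ for all $x$, then w.o.p.*
$$\sup_{s\le t}\big|\mathbb E[F(h_t)\mid\mathcal F_s]-\mathbb EF(h_t)\big|\le\Lambda\|\phi\|_2\sqrt{t+1}.$$

*(b) Suppose that we add or remove at most $n^C$ initial jobs, or switch off some clocks, only at distance more than $(\log n)^5\sqrt{t+1}$ from $x$. Then w.o.p. $h_t(x)$ is unchanged.*

Say that $g'$ is obtained from $g$ *by $m$ layers* if there are states $g=g_0,\dots,g_m=g'$ with $g_{i+1}=g_i+\mathbf 1_{B_i}$, where each site of $B_i$ has a neighbour that is at least as high in $g_i$.

We use two examples. Any state can be raised to a constant by repeatedly filling its lowest level. Also, if $B$ has no isolated sites, then $m\mathbf 1_B$ is obtained from $0$, and $0$ from $-m\mathbf 1_B$, by $m$ layers.

**Lemma 4 (Interpolation).** *Let $g'$ be obtained from $g$ by $m\le n^C$ layers, each with at most $M$ sites. There are random initial conditions $(h_0^\theta,p_0^\theta)$ for $0\le\theta\le m\Lambda$, independent of the clocks, with*
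$$g\le h_0^\theta\le g',\qquad 0\le p_0^\theta\le1,\qquad \sum_ap_0^\theta(a)\le M.$$
*For every $F$ with $|D_xF|\le2$ for all $x$, they satisfy, up to a negligible error,*
$$\mathbb E_{g'}F(h_t)-\mathbb E_gF(h_t)=\int\mathbb E\sum_xP_t^\theta(x)\,D_xF(h_t^\theta)\,d\theta .$$

### 5.2 A priori bounds and smoothing

**Lemma 5 (A priori bounds).** *Consider the flat start.*

*(a) For each $t$, w.o.p. $\|H_t\|_\infty\le n(\log n)^4$.*

*(b) Let $\ell\le n$, $0<\eta<1$ and $0\le k\le A\le n^2$, with $\eta^2A\ge\ell(\log n)^4$. For each $(x,t)$, the following implication holds w.o.p. If*
$$\|H_s\|_\infty\le A\quad\text{and}\quad[H_s]_\ell(y)\le k\qquad\text{for all }(t-A^2)^+\le s\le t,\ |y-x|\le3A,$$
*then $H_t(x)\le k+\eta A$. The same holds for $-H$.*

*(c) For $1\le T\le n^4$, w.o.p. $|h_t(x)-t|\le\Lambda T^{1/(d+2)}$ for all $x$ and all $t\le T$.*

*(d) For every edge $e$ and every $T>0$, we have $T^{-1}\int_0^T\mathbb E|\nabla_eh_t|\,dt\le1$.*

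For the next lemma, consider an arbitrary initial condition $(h_0,p_0)$ and numbers $M\ge1$ and $\mathcal E$ with
$$0\le p_0\le1,\qquad\sum_ap_0(a)\le M,\qquad\min_{m\in\mathbb Z}\sum_x(h_0(x)-m)^2\le\mathcal E. \tag{5}$$
Given a time scale $S$, write
$$\langle X\rangle=\frac1S\int_S^{2S}\mathbb E\sum_xX(x,t)\,dt.$$

**Lemma 6 (Smoothing).** *There are $C_1\ge1$ and $c_1\in(0,1/10)$ with the following property. Suppose that*
$$K\ge(\log n)^{C_1},\qquad K^{C_1}\le\ell\le L\le\min(n,\sqrt S),\qquad S\le n^{3.2}.$$
*Under (5), there are nonnegative random fields $Z$ and $G$ such that, for $t\in[S,2S]$,*
$$\big|[P_t]_\ell(x)-[P_t]_L(x)\big|\le K^{-1}+Z(x,t)+G(x,t),\qquad\langle G\rangle\le K^{C_1}L\Big(\frac M{\sqrt S}+\frac{\mathcal E}S\Big).$$
*Moreover, $\mathbb EZ(x,t)\le z(t)$, where $z$ does not depend on $x$ or on the initial condition, and the average of $z$ over $[S,2S]$ is at most $\ell^{-c_1}$.*

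The two random errors play different roles. The field $Z$ is small in mean at every site. The field $G$ may be concentrated, but its total is proportional to the size of the perturbation.

### 5.3 Halving the amplitude

From now on, $h$ has flat start. We prove the following implication, for a constant $C_0$ and all $A$ with $(\log n)^{C_0}\le A\le2n(\log n)^4$:

$(*)$ *If $\|H_t\|_\infty\le A$ holds w.o.p. on each unit time interval, then so does $\|H_t\|_\infty\le A/2$.*

Lemma 5(a) and $O(\log n)$ applications of $(*)$ give Theorem 2. Each application has $O(\log n)$ steps, and each step multiplies the failure probability by at most $n^C$. The total factor is $\exp(C(\log n)^3)$, so the failure probability stays negligible.

Assume the hypothesis of $(*)$. Let $C_2=d(2C_1+5)$ and $C_3=2C_1+3$. For a small constant $\kappa>0$, put
$$\eta=A^{-\kappa/4},\qquad\Gamma=A^{2(d+1)\kappa},\qquad y_0=\Gamma^{-C_2},\qquad K=\Gamma/y_0 .$$
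Choose powers of two
$$\ell\asymp A^{1-\kappa},\quad S_0\asymp K^{C_3}A^3,\quad S_1\asymp K^{2C_3}\max(n^2,A^2n),\quad S_*\asymp\min(S_1,A^{4-5\kappa}).$$

Fix $\kappa$ so small that $K^{10C_3}\le A^{c_1/2}$. Then take $C_0$ so large that $A^{\kappa/10}$ exceeds every factor $\Lambda$ below. These choices give $\ell^{-c_1}\le1/K$ and $S_0\le S_*\le S_1\le n^{3.2}$, as well as
$$\sqrt{S_1}/n\le A/K,\qquad\sqrt{S_0}/\ell\le A/K,\qquad\Lambda\sqrt{S_*}/\ell\le\eta A. \tag{6}$$
In particular, w.o.p. $\bar h_t-t$ changes by at most $\Lambda A/K$ during any period of length $2S_1$.

We first show that local averages are small at most places and times.

**Claim 1.** *Let $I$ be a time interval of length $S_1$, or let $I=[0,T]$ with $S_0\le T\le2S_1$. Then w.o.p. the average of $|[H_t]_\ell(x)|$ over $\mathbb T\times I$ is at most $\Lambda A/K$.*

*Proof.* For dyadic $S\ge S_0$, let $Y_S$ be the average of
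$$\big|\mathbb E\big[[H_t]_\ell(x)\mid\mathcal F_{t-u}\big]\big|$$
over $x\in\mathbb T$, $t\in I$ and $u\in[S,2S]$. By Lemma 3(a) and (6), w.o.p. the average in the claim is at most $Y_{S_0}+\Lambda A/K$.

Let $S\le\min(S_1,|I|)$. If $S=S_1$, put $L=n$. Otherwise, let $L$ be the largest power of two with
$$L\le\min\big(n,\ K^{-C_1-1}\sqrt S,\ K^{-C_1-1}S/A^2\big).$$
In both cases this inequality holds, $L\ge\ell$, and $\sqrt S/L\le CA/K$.

If $\|H_s\|_\infty\le A$, then at most $2A$ layers raise $h_s$ to a constant. From a constant state, $[h_u]_\ell-[h_u]_L$ has mean zero. Apply Lemmas 4 and 6 with $M=n^d$ and $\mathcal E=4A^2n^d$. They show that
$$\big|\mathbb E\big[[H_{s+u}]_\ell(x)-[H_{s+u}]_L(x)\mid\mathcal F_s\big]\big|$$
has average at most $\Lambda A/K$ over $x\in\mathbb T$ and $u\in[S,2S]$. For $s\le0$ this expression vanishes.

Since $[H]_n=0$, we get $Y_{S_1}\le\Lambda A/K$ when $|I|\ge S_1$. For $S<S_1$, Lemma 3(a) lets us replace the lag $u$ in $\mathbb E[[H_t]_L\mid\mathcal F_{t-u}]$ by any lag in $[2S,4S]$, at a cost of $\Lambda\sqrt S/L$. Also, $[H]_L$ is an average of translates of $[H]_\ell$. Hence, w.o.p.,
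$$Y_S\le Y_{2S}+\Lambda A/K.$$

Sum this inequality over the $O(\log n)$ scales. If $I=[0,T]$ with $T<S_1$, stop at the first $S\ge T$, where $Y_S=0$. ∎

An *$S$-cylinder* is the product of a cube of side $R=\min(n,\lfloor\sqrt S\rfloor)$ and a time interval of length $S$. Write $\mathsf D(k,S,y)$ for the following statement: in each $S$-cylinder, w.o.p. the set $\{(x,t):[H_t]_\ell(x)>k\}$ has relative measure at most $y$. Claim 1 implies $\mathsf D(\eta A,S_1,y_0)$.

**Claim 2.** *Let $0\le k\le A/2$.*

*(a) For dyadic $S$ with $S_*<S\le S_1$, the statement $\mathsf D(k,S,y_0)$ implies $\mathsf D(k+8\eta A,S/2,y_0)$.*

*(b) For $n^{-d-5}\le y\le y_0$, the statement $\mathsf D(k,S_*,y)$ implies $\mathsf D(k+8\eta A,S_*,y/2)$.*

*Proof.* We treat both parts together, assuming $\mathsf D(k,S,y)$. It suffices to consider a set $Q\times I$, where $Q$ has side $R$ and $|I|=S/4$.

Suppose first that $I\subset[0,2S]$. For (a), Claim 1 and translation invariance bound the time average of $\mathbb E|[H_t]_\ell(x)|$ by $\Lambda A/K$. Apply Lemma 3(a) to the average of $|[H_t]_\ell|$ over $Q$. It gives relative measure at most $\Lambda/(\eta K)$, which is much smaller than $y_0$. For (b), Lemma 3(a) and (6) give $|[H_t]_\ell|\le\eta A$ directly.

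Otherwise, let $s\ge0$ range over the interval of times for which $I\subset[s+S,s+2S]$.

*Step 1: the state at time $s$.* By (2), $[H_t]_\ell(x)$ has drift $O(1/\ell)$. Its martingale part has variance rate $O(\ell^{-d})$, and a unit shift of $x$ changes it by $O(A/\ell)$. Therefore, w.o.p.,
$$[H_t]_\ell(x)>k+\eta A\ \Longrightarrow\ [H_{t'}]_\ell(x')>k\quad\text{for }|x'-x|\le c\eta\ell,\ \ 0\le t-t'\le c\eta A\ell. \tag{7}$$

Consider the sites within distance $2(\log n)^6\sqrt S$ of $Q$ at which $[H]_\ell$ exceeds $k+\eta A$ at some time in $[s-A^2,s]$. Let $B_s$ be the union of the balls of radius $3A$ about these sites. By (7), a covering argument and $\mathsf D(k,S,y)$, the average of $|B_s|$ over $s$ is at most
$$\Lambda\Big(\frac A{\eta\ell}\Big)^{d+1}yR^d\le\Gamma yR^d.$$

By Lemma 5(b), w.o.p. $H_s\le k+2\eta A+A\mathbf 1_{B_s}$ within distance $(\log n)^6\sqrt S$ of $Q$. Call $s$ *admissible* if this inequality holds and $|B_s|\le M:=10\Gamma yR^d$. Admissibility is $\mathcal F_s$-measurable, and w.o.p. at least $4/5$ of the times $s$ are admissible.

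For admissible $s$, let $h^+_u$ start from $\lceil A\rceil\mathbf 1_{B_s}$ and use the clocks after time $s$. Put
$$F_{x,u}=\big([h_u^+]_\ell(x)-u-2\eta A\big)^+.$$
By Lemmas 1(a) and 3(b), w.o.p. $h_{s+u}\le h_u^++\lceil\bar h_s+k+2\eta A\rceil$ on all the $\ell$-cubes based in $Q$. Thus, for $x\in Q$,
$$[H_{s+u}]_\ell(x)>k+8\eta A\ \Longrightarrow\ F_{x,u}\ge2\eta A. \tag{8}$$

*Step 2: the conditional mean.* We show that
$$\mathbb E[F_{x,u}\mid\mathcal F_s]\le A\big(e_0(u)+e_s(x,u)\big), \tag{9}$$
where $e_0$ is deterministic and
$$\frac1S\int_S^{2S}e_0(u)\,du\le\frac\Lambda{\eta K},\qquad\frac1S\int_S^{2S}\sum_xe_s(x,u)\,du\le\frac{\Lambda M}{\eta\Gamma^2}. \tag{10}$$

Let $h^0$ be the flat start with the clocks after time $s$. By Claim 1, $\mathbb E|[h_u^0]_\ell(x)-u|$ has average at most $\Lambda A/K$ over $u\in[S,2S]$. This proves (9) when $B_s$ is empty. So assume that $M\ge1$.

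Interpolate from $h^0$ to $h^+$ by Lemma 4. The integrand is at most
$$[P_u^\theta]_\ell(x)\,\mathbf 1\big\{[h_u^\theta]_\ell(x)-u>2\eta A-1\big\}.$$
The indicator can equal one only if $[h_u^0]_\ell(x)-u>\eta A-1$ or $[h_u^\theta-h_u^0]_\ell(x)>\eta A$.

Apply Lemma 6 with $\Gamma^2$ in place of $K$, with $\mathcal E=4A^2M$, and with $L=\max(\ell,\lceil(\Gamma^2M)^{1/d}\rceil)$. Then $L\le R$ and $[P^\theta_u]_L\le\Gamma^{-2}$. We also have
$$L\big(S^{-1/2}+A^2/S\big)\le C\Gamma^{-2C_1-2}.$$
When $S=S_1$, this follows from $L\le n$. When $S\ge cA^{4-5\kappa}$, it follows from $y\le y_0$ and $\ell\le A$. Consequently $\langle G\rangle\le CM\Gamma^{-2}$.

Since $P^\theta_u\le4d$, the integrand is at most
$$\frac C{\eta A}\big|[h_u^0]_\ell(x)-u\big|+Z(x,u)+G(x,u)+\frac2{\Gamma^2\eta A}[h_u^\theta-h_u^0]_\ell(x).$$
The first two terms, together with the value at $\theta=0$, make up $e_0$. The last two make up $e_s$. Now (10) follows, because $\sum_x(h_u^\theta-h_u^0)(x)\le2AM$ and $\theta$ ranges over an interval of length at most $\Lambda A$.

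*Step 3: part (a).* Apply Lemma 3(a) to the average of $F_{x,u}$ over $x\in Q$. Its deviation is at most $\Lambda\sqrt S/R\le\Lambda A/K$. By (8)–(10), the set above level $k+8\eta A$ has relative measure at most
$$\Lambda\eta^{-2}\big(K^{-1}+y_0/\Gamma\big)=2\Lambda\eta^{-2}y_0/\Gamma$$
in $Q\times I$. Passing to $S/2$-cylinders costs a constant factor, and (a) follows.

*Step 4: part (b).* For $S=S_*$, Lemma 3(a) and (6) show that w.o.p. each $F_{x,u}$ is within $\eta A$ of its conditional mean.

For each $t\in I$, at least half of the times $s$ are admissible and satisfy $e_0(t-s)\le\eta/2$. If $[H_t]_\ell(x)>k+8\eta A$, then (8) and (9) force $e_s(x,t-s)\ge\eta/2$ for these $s$. Average over $s$ and use (10). The relative measure is then at most $\Lambda\eta^{-2}y/\Gamma\le y/2$. ∎

We can now prove $(*)$. Start from $\mathsf D(\eta A,S_1,y_0)$. Apply Claim 2(a) until $S=S_*$, and then Claim 2(b) until $y\le n^{-d-5}$. This takes $O(\log n)$ steps, and ends at a level $k\le C\eta A\log n$.

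By (7), a single point above $k+\eta A$ would now violate the measure bound. So w.o.p. $[H]_\ell\le k+\eta A$ everywhere. Lemma 5(b) then gives $H\le k+2\eta A\le A/4$ at integer times, and hence $H\le A/2$ at all times.

The argument for $-H$ is the same, with initial state $-\lceil A\rceil\mathbf 1_{B_s}$ in Claim 2. This proves $(*)$ and Theorem 2. ∎

## Appendix A. Proofs of Lemmas 1, 3, 4 and 5

### A.1 Proof of Lemma 1

Suppose that $h\le h'$, that a token points to $x$ in $h$, and that $h(x)=h'(x)$. Then it also points to $x$ in $h'$. This proves (a).

For (b), put $w=h'-h-m$. If a ring on the edge $\{x,y\}$ is routed to $x$ in $h$ and to $y$ in $h'$, then $w(x)-w(y)\ge1$. The sum $\sum w^2$ then decreases by $2(w(x)-w(y)-1)$. So $\sum w^2$ never increases.

Suppose that $|\nabla_eh|\le k$ and $|\nabla_eh'|\ge k+2$. Ring tokens on $e$. As long as the two systems agree, $w$ is unchanged and $|\nabla_eh|$ moves towards zero. When $|\nabla_eh|=0$, one of the two tokens on $e$ makes them disagree.

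Hence some sequence of at most $k+1$ rings produces a drop of at least $2$ in $\sum w^2$ at $e$. With probability at least $c^{k+1}$, this sequence occurs during the next $k+1$ time units, with no other ring on an edge touching $e$. Integrating over time and summing over $e$ proves (b). ∎

### A.2 Proof of Lemma 3

(a) Let $\phi^*(b)$ be the larger value of $\phi$ at the endpoints of token $b$. Suppose that token $a$ rings at time $s$. By Lemma 2, the martingale $\mathbb E[F(h_t)\mid\mathcal F_s]$ jumps by at most $\sum_b\Pi(a,b)\phi^*(b)$. Here $\Pi$ is the expected averaging matrix over the remaining time, started from $h_{s-}$.

The matrix $\Pi$ is doubly stochastic. So the jumps are at most $\|\phi\|_\infty$, and the predictable quadratic variation is at most $Ct\|\phi\|_2^2$.

We conclude by Freedman's inequality [9]. A martingale with jumps at most $b$ and predictable quadratic variation at most $V$ deviates by $z$ with probability at most $2\exp(-z^2/(2V+2bz))$.

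(b) We use the weights of Davies [6]. An extra job at $y$ stays there until $y$ first fires, and Lemma 2 applies from then on. Let $\psi(a)$ be the distance of token $a$ from $y$, and put $b=(t+1)^{-1/2}$.

By the Cauchy–Schwarz inequality, averaging over a block multiplies its contribution to $\sum_ae^{2b\psi(a)}p(a)^2$ by at most
$$\big(\operatorname{avg}e^{2b\psi}\big)\big(\operatorname{avg}e^{-2b\psi}\big)\le1+Cb^2.$$
Firing rates are bounded, so $\mathbb E\sum_ae^{2b\psi(a)}p_t(a)^2\le C$. Thus w.o.p. the extra job is within distance $\frac12(\log n)^5\sqrt{t+1}$ of $y$ at time $t$.

Changes to the initial state can be made one job at a time. For clocks that were switched off, restore their rings one at a time, in chronological order. Each restored ring creates one extra job in a process that afterwards uses only the remaining tokens, so the same estimate applies. ∎

### A.3 Proof of Lemma 4

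Treat the layers in turn. Raise the sites of $B_i$ at independent exponential values of $\theta$, with rate one. After $\theta$ has increased by $(\log n)^5$, w.o.p. the layer is complete.

Each site of $B_i$ that has not yet been raised has a neighbour at least as high. So some token points to it. Let $p_0^\theta$ equal one on one such token for each of these sites, and zero elsewhere.

The derivative of $\mathbb EF(h_t^\theta)$ in $\theta$ is the sum of the effects of raising these sites individually. Lemma 2 identifies this sum with the stated integrand. ∎

### A.4 Proof of Lemma 5

(a) Let $\Phi=\sum_x\cosh(bH(x))$ and $u=\sinh(bH)$. By (2), the drift of $\Phi$ is at most
$$-cb\sum_e|\nabla_eu|+Cb^2\Phi.$$

Let $m$ be a median of $u$, and suppose that $m\ge0$; the other case is symmetric. Since $\sum H=0$, convexity gives $\sum u^-\ge n^dm/2$. Hence $\sum|u|\le3\sum|u-m|$.

By (1), with $b=c/n$ and $c$ small, the drift is at most $-b^2\Phi+n^d$. So $\mathbb E\Phi\le n^C$ at all times, and Markov's inequality proves (a).

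(b) Put $k'=k+\eta A/2$, $u=e^{b(H-k')}$, $\psi(y)=e^{-b|y-x|}$ and $\Phi=\sum\psi u$. Here $b=c\eta/\ell$ with $c$ small. By (2), the drift of $\Phi$ is at most
$$-c'b\sum_e\psi|\nabla_eu|+Cb^2\Phi,$$
where $\psi$ is evaluated at either endpoint of $e$ and $c'$ does not depend on $c$.

While the hypotheses hold, $u\le1$ on a fraction at least $\eta/5$ of each $\ell$-cube based within distance $3A$ of $x$. Also, $\psi u\le1$ at distance at least $A$ from $x$. Applying (1) to $(u-1)^+$ gives
$$\Phi\le\frac{C\ell}\eta\sum_e\psi|\nabla_eu|+n^d.$$
The drift is therefore at most $-b^2\Phi+n^d$.

Kill the process when a hypothesis fails. At time $t-A^2$ we have $\Phi\le n^de^{bA}$, and at time zero we have $\Phi\le n^d$. Since $bA\ge1$, the expectation of the killed process at time $t$ is at most $n^C$. Markov's inequality applies, because $b\eta A\ge c(\log n)^4$. The proof for $-H$ is identical.

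(c) Take $\ell=\lfloor T^{1/(d+2)}\rfloor$. Lemma 3(a) bounds $|[H_t]_\ell|$ and $|\bar h_t-t|$ by $\Lambda\ell$. Start from (a), and apply (b) repeatedly with $\eta=1/4$. Each application halves the bound on $\|H_t\|_\infty$, until that bound is at most $\Lambda\ell$.

(d) By (2), the drift of $\sum_x(h_t(x)-t)^2$ equals $n^d-d^{-1}\sum_e|\nabla_eh_t|$. Integrate, and use the symmetry among the $dn^d$ edges. ∎

## Appendix B. Proof of Lemma 6

Throughout this appendix, $(h_0,p_0)$ satisfies (5). Put
$$f_t(x)=\frac1{2d}\sum_{y\sim x}p_t(x,y)\in[0,1].$$
Then $[P_t]_r=2d[f_t]_r+O(1/r)$, so it suffices to study $f$. For the flat start $h^0$, define
$$v(T)=1+\frac1T\int_0^T\mathbb E(h^0_t(x)-t)^2\,dt.$$

### B.1 Controlling gradients away from defects

Choose scales $1\le\tau_0<\dots<\tau_J=S$, with $\tau_{j+1}\ge4\tau_j$ and $J\le C\log\log n$. Put $W=\tau_0(\log n)^5$, and assume that $W\le S$.

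**Lemma 7.** *There are indicator fields $\beta_0,\dots,\beta_{J-1}$, which depend only on the clocks, and a nonnegative field $G_0$, with the following properties.*

*(a) For each $x$ and each $t\in[S,3S]$, w.o.p.*
$$\frac1W\int_t^{t+W}\sum_j\beta_j(x,s)\,ds\le\frac1{10}\quad\Longrightarrow\quad\max_{e\ni x}|\nabla_ef_t|\le G_0(x,t).$$

*(b) The expected total variation of $p$ during $[0,5S]$, summed over tokens, is at most $\Lambda M\sqrt S$. Moreover,*
$$\langle G_0\rangle\le\Lambda\tau_0\big(M/\sqrt S+\mathcal E/S\big),$$
*and the same bound holds for the average over $[S,3S]$.*

*(c) For $j\le J-2$, the field $\beta_j$ is stationary in space and time, and $\mathbb E\beta_j\le\Lambda v(4\tau_{j+1})/\tau_j$. The value $\beta_j(x,t)$ depends only on the clocks in $[t-2\tau_{j+1},t]$. W.o.p. it agrees with a function of the clocks within distance $(\log n)^6\sqrt{\tau_{j+1}}$ of $x$. The field $\beta_{J-1}$ is stationary in space, and satisfies the mean bound on average over $[S,4S]$.*

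*Proof.* **Defects.** Choose ages $s_j\in[\tau_j,2\tau_j]$ for $j<J$. Let $h_t^{(j)}$ be the state at time $t$ of the process started flat at time $t-s_j$. Let $h^{(J)}$ start flat at time zero. All these processes use the same clocks.

An edge is *near* $x$ if it has an endpoint within distance one of $x$. For a constant $k_0$, put $\beta_j(x,t)=1$ if some edge $e$ near $x$ satisfies
$$|\nabla_eh_t^{(j)}|\le k_0+j,\qquad|\nabla_eh_t^{(j+1)}|\ge k_0+j+2 .$$
Define $\beta_J$ in the same way, with $h$ in place of $h^{(J+1)}$. By Lemma 1(b), $\mathbb E\int\sum_x\beta_J\,dt\le\Lambda\mathcal E$.

Now choose the ages independently and uniformly. Apply Lemma 1(b) for each fixed value of $s_{j+1}-s_j$, and then average over that value. This bounds the averaged value of $\mathbb E\beta_j$ by $\Lambda v(4\tau_{j+1})/\tau_j$. For $j=J-1$, the time $t\in[S,4S]$ plays the role of $s_J$.

By Markov's inequality and Lemma 5(d), we can fix deterministic ages for which all these bounds hold, up to a factor $10J$, and for which $\mathbb E|\nabla_eh_t^{(0)}|\le10$. Together with Lemma 3(b), this proves (c).

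**Total variation.** The entropy $-\sum_ap_t(a)\log p_t(a)$ lies between $0$ and $CM\log n$. Suppose that a firing has block mass $m$ and changes $p$ by $V$ in $\ell^1$. By Pinsker's inequality, it increases the entropy by at least $V^2/(2m)$.

The expected sum of the block masses during $[0,5S]$ is at most $CMS$. The Cauchy–Schwarz inequality now gives the first bound in (b).

**Open sites.** Put $k=k_0+J+1$. Call $y$ *open* at time $t$ if $|\nabla_eh_t|\le k$ for all $e\ni y$. Let $o_y(t)$ be the oscillation of $p_t$ over the $4d$ tokens on the edges at $y$.

Suppose that $y$ is open. For each neighbour $z$, ring the token $(z,y)$ until $z$ is higher than $y$. This takes at most $k+1$ rings and does not raise $y$. All $4d$ tokens then point to $y$, and one further ring makes their values equal. Their total variation during this sequence is at least $o_y(t)$.

With probability at least $c^k\ge1/\Lambda$, the sequence occurs within time $Ck$, with no other ring near $y$. Therefore
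$$\mathbb E\int_S^{4S}\sum_yo_y(t)\mathbf 1\{y\text{ open}\}\,dt\le\Lambda M\sqrt S. \tag{11}$$

**Conclusion.** Call $x$ *calm* if $|\nabla_eh^{(0)}|\le k_0$ on all edges near $x$. For large $k_0$, this has probability at least $9/10$. It depends only on the preceding $2\tau_0$ time units. By Hoeffding's inequality, w.o.p. $x$ is calm for at least half of $[t,t+W]$.

Under the hypothesis of (a), at least $2/5$ of this window consists of calm times with $\beta_0=\dots=\beta_{J-1}=0$. At such a time $s$, either $\beta_J(x,s)=1$, or $x$ and all its neighbours are open. In both cases,
$$\max_{e\ni x}|\nabla_ef_s|\le\beta_J(x,s)+\sum_{|y-x|\le1}o_y(s)\mathbf 1\{y\text{ open}\}.$$

Let $G_0(x,t)$ be $5/2$ times the window average of the right side, plus the total variation of $f$ at $x$ and its neighbours during the window. Then (a) holds. The bounds on $\beta_J$ and on the total variation, together with (11), give (b). ∎

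### B.2 A variance exponent below one half

**Lemma 8.** *There is $\sigma>0$ such that $v(T)\le\Lambda T^{1/2-2\sigma}$ for $1\le T\le n^{3.5}$.*

*Proof.* For $d\ge3$ this follows from Lemma 5(c). Let $d=2$. Then that lemma gives only $v(T)\le\Lambda\sqrt T$. We gain a small power by waiting for defects to disappear.

Put $\zeta=10^{-3}$, and let $A=\Lambda T^{1/4}$ be the bound in Lemma 5(c). We may assume that $T$ exceeds a large power of $\log n$. Set
$$S=A^{4-4\zeta},\qquad\ell=\lfloor A^{1-\zeta}\rfloor,\qquad L=\lfloor A^{1+\zeta}\rfloor .$$
We first show that, for $M=n^2$ and $\mathcal E=4A^2n^2$,
$$n^{-2}\big\langle|[f]_\ell-[f]_L|\big\rangle\le\Lambda A^{-3\zeta}. \tag{12}$$

Use Lemma 7 with $\tau_j=A^{(4+j)\zeta}$. Then $J$ is a constant, and
$$\mathbb E\beta_j\le\Lambda\tau_j^{-1/2}A^{\zeta/2}.$$
Put $r_j=\tau_j^{1/2}A^{-2\zeta}$ and $\omega=A^{-2+4\zeta}$. The mean variation of $p$ per site and per unit time is at most $\Lambda\omega$.

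**Comparing two sites.** We claim the following for $\tau_j\le A^{1.8}$ and $|z|\le r_j$. There are nonnegative fields $U$ and $V$ such that, w.o.p.,
$$V(x,t)<1\quad\Longrightarrow\quad|f_t(x+z)-f_t(x)|\le U(x,t). \tag{13}$$
Here $n^{-2}\langle U\rangle\le\Lambda\tau_j\omega$. The field $V$ is a space-time convolution of $\sum_{j\le i<J}\beta_i$ with a deterministic nonnegative kernel, of mass at most $C|z|$ and time extent at most $\Lambda\tau_j$. All the windows used below have length $o(S)$, so the bounds of Lemma 7 on $[S,3S]$ suffice.

For $j=0$, the claim is Lemma 7. To pass from $j$ to $j+1$, split $z$ into at most $CA^{\zeta/2}$ steps of length at most $r_j$. Let $U'$ and $V'$ be the sums of the corresponding fields. Write $V'=V'_1+V'_2$, where $V_1'$ is the contribution of $\beta_j$.

We have $\mathbb EV_1'\le\Lambda A^{-\zeta}$, and $V_1'$ has time dependence range $O(\tau_{j+1})$. So w.o.p. $V_1'<1/2$ on at least $3/4$ of the window $[t,t+\tau_{j+1}(\log n)^5]$.

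Let $V$ be eight times the window average of $V_2'$. If $V<1$, then $V'<1$ on at least half of the window. We may therefore take $U$ to be twice the window average of $U'$, plus the variation of $f$ at $x$ and $x+z$ during the window. Its mean is at most $\Lambda\omega(A^{\zeta/2}\tau_j+\tau_{j+1})$. This proves (13).

**Comparing two averages.** Take $j$ with $\tau_j=A^{1.8}$, and put $a=\lfloor A^{1/4}\rfloor$. For $|z|\le r_j$, use (13) to compare $x$ with $x+z$, and each of these two sites with every site of its $a$-cube. Since $a^3\le r_j$, this gives (13) for $[f]_a$, with kernel mass at most $Cr_j$ and the same bound on $U$.

Repeat the waiting step once more, with a window of length $A^{2+10\zeta}(\log n)^5$. This time, let $V_1'$ contain all the levels $i\ge j$ with $\tau_{i+1}\le A^{2+10\zeta}$. Its mean is again small.

Averaging conserves mass, so only firings near the boundary of a cube change the average over that cube. The mean variation of $[f]_a$ during the window is therefore at most $\Lambda\omega A^{2+10\zeta}/a$, which is at most $\Lambda\omega\tau_j$. The remaining levels have mean at most $\Lambda A^{-1-4\zeta}$.

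Since $0\le f\le1$, the difference of the two averages is at most $U+V$. Splitting any $z$ with $|z|\le CL$ into $CL/r_j$ steps gives
$$n^{-2}\big\langle|[f]_a(\cdot+z)-[f]_a|\big\rangle\le\Lambda\frac L{r_j}\tau_j\omega+\Lambda LA^{-1-4\zeta}\le\Lambda A^{-3\zeta}.$$
Replacing $f$ by $[f]_a$ changes its $\ell$- and $L$-averages by $O(a/\ell)$. This proves (12).

**The variance.** Now let $h$ have flat start. For $t\in[2S,T]$ and $u\in[S,2S]$, write $\mathbb E'=\mathbb E[\,\cdot\mid\mathcal F_{t-u}]$. Then
$$h_t-t=\big(h_t-[h_t]_\ell\big)+\big([h_t]_\ell-\mathbb E'[h_t]_\ell\big)+\mathbb E'\big([h_t]_\ell-[h_t]_L\big)+\big(\mathbb E'[h_t]_L-t\big).$$
Average the expected absolute values over $x$, $t$ and $u$.

- The first term is at most $C\ell$, by Lemma 5(d).
- The second is at most $\Lambda\sqrt S/\ell$, by Lemma 3(a).
- The third is at most $\Lambda A^{1-3\zeta}$. To see this, raise $h_{t-u}$ to a constant by at most $2A$ layers, and use Lemma 4 and (12).
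- The fourth is at most $\Lambda\sqrt T/L$, by Lemma 3(a).

Each of these is at most $\Lambda A^{1-\zeta}$. The times $t\le2S$ form a fraction at most $\Lambda A^{-4\zeta}$ of $[0,T]$. Since $|h_t-t|\le A$ w.o.p., we obtain
$$v(T)\le\Lambda A^{2-\zeta}\le\Lambda T^{1/2-\zeta/4}.\qquad∎$$

### B.3 Isoperimetry outside the defects

Put $\nu=\sigma/(10d)$. Choose the scales in Lemma 7 so that $\tau_{j+1}=\tau_j^{1+\nu}$ and $\tau_0\in[K^{4/\nu},K^{8/\nu}]$. Then $J\le C\log\log n$. For large $C_1$, Lemma 8 gives
$$\mathbb E\beta_j\le\tau_j^{-1/2-\sigma}, \tag{14}$$
with a time average when $j=J-1$.

Fix $t\in[S,2S]$. Let $\mathcal D_j$ be the set of sites at which the average of $\beta_j$ over $[t,t+W]$ exceeds $1/(10J)$. Outside $\bigcup_j\mathcal D_j$, Lemma 7(a) bounds the gradient of $f_t$ by $G_0$.

Put $\ell_j=(\log n)^7\sqrt{\tau_{j+1}}$. Call a box of size $\ell_j$ *spoiled* if it contains more than $\tau_j^{-\sigma/4}\ell_j^{d-1}$ sites of $\mathcal D_j$. For $j\le J-3$, (14) and Markov's inequality show that a given box is spoiled with probability at most $\tau_j^{-\sigma/2}$.

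For a set of sites $E$ and a box $Q$, let $\varphi(Q)$ be the smaller of the densities of $E$ and of its complement in $Q$. Let $N_j(Q)$ count the edges of $Q$ that join $E$ to its complement and have no endpoint in $\bigcup_{i<j}\mathcal D_i$.

**Claim 3.** *W.o.p., for all $E$, all $j\le J-2$, and all boxes $Q$ of size $r\in[\ell_j,\ell_{j+1}]$ with $r\le n$,*
$$\varphi(Q)\le a_jr^{1-d}N_j(Q)+\epsilon_j,\qquad\text{where }a_j\le\Lambda,\quad\epsilon_j\le\Lambda\tau_0^{-\nu/2}. \tag{15}$$

*Proof.* For $j=0$ this is (1), with $\epsilon_0=0$. Assume (15) at level $j$, and let $Q$ have size $r\in[\ell_{j+1},\ell_{j+2}]$.

Partition $Q$ into a grid of boxes of size $\ell_j/2$. Let $Q'$ range over the unions of $2^d$ adjacent grid boxes. These have size $\ell_j$ and bounded overlap, and there are at most $C\tau_j^{2d\nu}$ of them. The expected number of spoiled boxes $Q'$ is therefore at most one.

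By Lemma 7(c), up to a negligible event, the events that these boxes are spoiled split into boundedly many independent families. Hence w.o.p. at most $C(\log n)^4$ of the boxes are spoiled. This event does not depend on $E$.

Colour each grid box according to whether $E$ has a majority in it. Then $\varphi(Q)$ is at most the fraction of sites that disagree with the colour of their box, plus the volume fraction of the rarer colour. Any two adjacent boxes of different colours lie in some $Q'$ with $\varphi(Q')\ge c$. Applying (1) to the colouring gives
$$\varphi(Q)\le C\Big(\frac{\ell_j}r\Big)^d\sum_{Q'}\varphi(Q')+C\Big(\frac{\ell_j}r\Big)^{d-1}\#\{Q':\varphi(Q')\ge c\}. \tag{16}$$

If $Q'$ is not spoiled, the induction hypothesis gives
$$\varphi(Q')\le a_j\ell_j^{1-d}N_{j+1}(Q')+\epsilon_j+Ca_j\tau_j^{-\sigma/4}.$$
The last two terms add up to less than $c/2$. So each unspoiled box counted in the second term of (16) has $N_{j+1}(Q')\ge c\ell_j^{d-1}/(2a_j)$. The spoiled boxes contribute at most $\Lambda\ell_j/r$ to (16), because $d\ge2$.

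This proves (15) at level $j+1$, with
$$a_{j+1}=Ca_j,\qquad\epsilon_{j+1}=C\big(\epsilon_j+a_j\tau_j^{-\sigma/4}+\Lambda\tau_j^{-\nu/2}\big).$$
Since $C^J\le\Lambda$, the stated bounds follow. ∎

We now finish the proof of Lemma 6. For large $C_1$, we have $\ell_0\le\ell\le L\le\ell_{J-1}$.

Join the cubes of sides $\ell$ and $L$ based at $x$ by $O(\log n)$ nested cubes $Q_r(x)$, whose consecutive sides have ratio at most two. The densities of $E$ in two consecutive cubes differ by at most $2^d\varphi$ of the larger cube.

Apply Claim 3 to the level sets $E=\{f_t>\alpha\}$, and integrate over $\alpha\in(0,1)$. An edge $e$ is cut for a set of levels of measure $|\nabla_ef_t|$. This is at most $G_0$ away from the defects, and it is always at most one.

Let $j(r)$ satisfy $\ell_{j(r)}\le r\le\ell_{j(r)+1}$. We obtain, w.o.p.,
$$\big|[P_t]_\ell(x)-[P_t]_L(x)\big|\le\frac C\ell+\Lambda\tau_0^{-\nu/2}+\Lambda\sum_rr^{1-d}\sum_{y\in Q_r(x)}G_0(y,t)+\Lambda\sum_rr^{1-d}\sum_{i\ge j(r)}|\mathcal D_i\cap Q_r(x)| .$$

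The first two terms add up to at most $1/K$. Let $G$ be the third term. By Lemma 7(b),
$$\langle G\rangle\le\Lambda L\tau_0\big(M/\sqrt S+\mathcal E/S\big),$$
which is the required bound once $C_1$ is large.

Let $Z$ be the fourth term, plus $4d$ times the indicator of the negligible exceptional event. This field depends only on the clocks. We have $r\le\Lambda\tau_{j(r)}^{1/2+2\nu}$. By (14), the time average of $\mathbb EZ(x,t)$ is therefore at most
$$\Lambda\sum_rr\,\tau_{j(r)}^{-1/2-\sigma}\le\Lambda\ell^{-\sigma/2}\le\ell^{-\sigma/4}.$$
This proves Lemma 6 with $c_1=\sigma/4$. ∎
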